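\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\def\eps{\varepsilon}
\def\lam{\lambda}
\def\la{\langle}
\def\ra{\rangle}
\def\E{\mathbb E}
\def\CC{\mathcal C}
\def\SN{\mathcal S}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PSD}{\mathbb{S}_+}
\newcommand{\conv}{\mathrm{conv}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{problem}{Problem}

\newcommand{\pr}{\noindent {\bf Proof: \, }}

\title{On approximation of efficiently computable convex bodies by projections of spectrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a convex body can have a polynomial time membership oracle and yet
admit no constant factor approximation by a linear or semidefinite program of
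sub-exponential size. For every $\lam\ge 1$ there are $n$-dimensional symmetric
bodies with such an oracle whose approximation within the factor $\lam$ by a
projection of a section of the cone of positive semidefinite $N\times N$ matrices
requires $N\ge \exp(c\lam^{-9}n)$. We also construct an explicit symmetric body with a
polynomial time oracle whose Banach--Mazur distance to every such projection is at least
$$
   c(\eps)\, \frac{n^{1/3-\eps}}{\ln N}.
$$
Without symmetry we obtain $cn/\ln N$. For $Cn^2\le N\le e^n$ this is the largest
order possible for any convex body, with or without an oracle.

\bigskip

\noindent {\bf 2020 Subject Classification}: Primary: 52A23, 52A27;
\newline Secondary: 52B55, 90C22, 05B35.
\end{abstract}

\section{Introduction}
\label{intro}

Barvinok and Veomett \cite{BV} proposed to measure the complexity of a convex body
by the time needed to decide whether a point belongs to it, or to a set approximating it.
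The main general method of building such a {\em membership oracle} is to lift the body
to a simpler one in a higher dimension. Denote by $\SN_N$ the class of compact sets which are
affine images of affine sections of the cone $\PSD^N$ of positive semidefinite
$N\times N$ matrices. These are the sets described by semidefinite programs of size $N$.
Diagonal matrices alone give all projections of polytopes with $N$ facets.
For a convex body $B\subset\R^n$ put
$$
   d_N(B)=\inf\{ d(B,K) \mid K\in\SN_N \mbox{ is a convex body in } \R^n\},
$$
where $d(\cdot,\cdot)$ is the Banach--Mazur distance.

Answering a question from \cite{BV}, Litvak, Rudelson and Tomczak-Jaegermann \cite{LRT}
proved that some symmetric bodies cannot be approximated within the factor 2 by a projection
of a polytope with fewer than $e^{cn}$ facets. Their bodies are random polytopes, and the proof
rests on the fact that there are many more of them than there are lifts. Such an argument
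says nothing about bodies with a short description. It therefore leaves open
whether lifts capture the property for which they were introduced.

\begin{problem}
Let $B\subset\R^n$ be a symmetric convex body with a polynomial time membership oracle.
Is $d_N(B)$ bounded by a constant for some $N$ polynomial, or at least sub-exponential, in $n$?
\end{problem}

We say that a family of bodies has a {\em polynomial oracle} if each $n$-dimensional
member is specified by a string of $n^{O(1)}$ bits, and a single deterministic algorithm, given
this string and a rational point, decides membership in polynomial time. As in \cite{BV},
the time spent on producing the string is not counted.

For linear programs, obstructions come from the semidefinite cone itself \cite{BFPS, F}.
For semidefinite programs the known lower bounds for explicit sets are of two kinds.
Lee, Raghavendra and Steurer \cite{LRS} proved super-polynomial bounds for approximating
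constraint satisfaction problems within a constant factor, and Kothari and Lin \cite{KL}
recently improved them to $\exp(cn/\ln^2 n)$, where $n$ is the number of variables.
These problems are NP-hard. On the other hand, the matching polytope has a polynomial
oracle and requires linear \cite{R2} and semidefinite \cite{OAI} lifts of size exponential
in the number of vertices of the graph. But this holds only at high precision: the matching
polytope is within the factor $1+\eps$ of a polytope with $n^{O(1/\eps)}$ facets.

Our main result solves the problem in the negative, for every constant and with a
bound exponential in the dimension. In all three theorems below the running time of the
oracle is bounded by a polynomial which does not depend on $N$.

\begin{theorem}\label{mainth}
For all $n\ge1$ and $N\ge 3$ there is a symmetric convex body $B\subset\R^n$ with a polynomial
oracle such that
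$$
   d_N(B)\ge c\left(\frac{n}{\ln N}\right)^{1/9},
$$
where $c>0$ is an absolute constant. The body has the form
$$
  B=\conv\Big\{\sum_{i\in I}\pm e_i \ \Big|\ (\phi_i)_{i\in I} \mbox{ are linearly independent}\Big\}
$$
for certain vectors $\phi_1,\ldots,\phi_n$ over a finite field.
\end{theorem}

A linear function can be maximized over this body by sorting and Gaussian elimination.
Nevertheless, for a suitable choice of the $\phi_i$, approximating it within the factor
$\lam$ requires size $\exp(c\lam^{-9}n)$.

For smaller $N$ we obtain a much larger distance. The next statement should be compared
with John's theorem, by which every symmetric body is within $\sqrt n$ of an ellipsoid.

\begin{theorem}\label{third}
For every $\eps\in(0,1/3)$ and every $n$ there is an explicit symmetric convex body $B\subset\R^n$
with a polynomial oracle such that for all $N\ge3$
$$
   d_N(B)\ge c(\eps)\,\frac{n^{1/3-\eps}}{\ln N}.
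$$
The oracle needs no precomputed data; the exponent in its running time depends on $\eps$.
\end{theorem}

If symmetry is not required, we determine the order of the worst case.

\begin{theorem}\label{nonsym}
For all $n\ge1$ and $N\ge3$ there is a convex body $B\subset\R^n$ with a polynomial oracle such that
$$
   d_N(B)\ge c\,\frac{n}{\ln N}.
$$
\end{theorem}

Indeed, Nasz\'odi \cite{N} showed that any convex body in $\R^n$ is within the factor $1/\theta$ of
a polytope with at most $Cn(1-\theta)^{-n}\ln(e(1-\theta)^{-n})$ vertices. The choice
$\theta=(\ln N)/(4n)$ gives $d_N(B)\le 4n/\ln N$ for every $B$ and $Cn^2\le N\le e^n$.
Thus, in the worst case, bodies with a fast oracle are as hard to approximate as arbitrary ones.
A lower bound of the order $n/\ln N$ for approximation by polytopes with $N$ vertices or facets,
with the center fixed at the barycenter and with no claim about oracles, is due to Huang and
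Rudelson \cite{HR}.

In the symmetric case our bounds are not known to be sharp. We do not know whether the exponent
$1/3$ in Theorem~\ref{third} can be replaced by $1/2$.

The proofs play two properties of algebraic codes against each other. A random codeword looks
like a random word on every small set of coordinates, and we show that a small semidefinite
program cannot separate the two. But a codeword imposes few linear conditions on interpolating
polynomials, while a random word imposes many. This is the basis of the decoding algorithms
of Sudan \cite{Su} and of Coppersmith and Sudan \cite{CS}, and a matroid polytope turns it into
a {\em convex} test. The contrast between local uniformity and algebraic decoding was used against
tests of low degree in \cite{HW, BHJK}. Matroids which are hard to describe or to approximate
were found by counting in \cite{R1, BH}; those have no short description.

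Section~\ref{notat} contains the notation, the construction of the vectors $\phi_i$, and the
statement of a general lower bound for $d_N$, Theorem~\ref{mt}. In Section~\ref{main} we deduce
Theorems~\ref{mainth}--\ref{nonsym} from it. Theorem~\ref{mt} is proved in Section~\ref{last}.

\section{Notation and Preliminaries}
\label{notat}

The letters $c,C,C_0$ denote positive absolute constants, and $[m]=\{1,\ldots,m\}$.
For a vector $z$, the vectors $|z|$ and $z_+$ and inequalities between vectors are understood
coordinatewise. The indicator vector of a set $S$ is ${\bf 1}_S$. For a symmetric convex body
$B$ we write $\|\cdot\|_B$ for its norm and $B^\circ$ for its polar, so that
$\|\xi\|_{B^\circ}=\max_{z\in B}\la \xi,z\ra$.

The distance $d(B,K)$ is the infimum of those $\lam\ge1$ for which there are a point $b\in B$ and a
non-degenerate affine image $K'$ of $K$ with
\begin{equation}\label{bm}
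   b+\lam^{-1}(B-b)\subset K'\subset B .
\end{equation}
The class $\SN_N$ is closed under affine images and affine sections, and $K\in\SN_N$ implies
$K-K\in\SN_{2N}$ (use block diagonal matrices). Projecting (\ref{bm}) onto a factor, we get
\begin{equation}\label{prod}
   d_N(B_1\times B_2)\ge d_N(B_1).
\end{equation}
In particular, we may raise the dimension of an example by multiplying it by a cube.

We use the factorization theorem of Gouveia, Parrilo and Thomas \cite{GPT}, with a
rescaling of the type introduced in \cite{BDP}. We include the short argument.

\begin{fact}\label{factor}
Let $K\in\SN_N$ be a symmetric convex body, and let $(\xi_x)\subset K^\circ$ and $(z_y)\subset K$ be
finite families. Then there are $r\le N+1$ and matrices $A(x),Q(y)\in\PSD^r$ such that
$$
   \tr A(x)Q(y)=1-\la \xi_x,z_y\ra,\qquad \tr A(x)\le r,\qquad \tr Q(y)\le 2 .
$$
\end{fact}

\pr
Write $K=\pi(H\cap\PSD^N)$, where $H$ is an affine subspace and $\pi$ is an affine map. Passing to a face of the cone,
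we may assume that $H$ contains a positive definite matrix. By conic duality, the function
$1-\la\xi_x,\pi(Z)\ra$ agrees on $H$ with $\tr A_xZ+a_x$ for some $A_x\succeq0$ and $a_x\ge0$.
Choose $Z_y\in H\cap\PSD^N$ with $\pi(Z_y)=z_y$, and put $A(x)=A_x\oplus a_x$, $Q(y)=Z_y\oplus1$.

If all $A(x)$ vanish, replace $Q(y)$ by $0$. Otherwise compress all matrices to the span of
the ranges of the $A(x)$, and let $r$ be its dimension. Let $A_0$ maximize the determinant on $\conv\{A(x)\}$.
Replacing $A(x)$ by $A_0^{-1/2}A(x)A_0^{-1/2}$ and $Q(y)$ by $A_0^{1/2}Q(y)A_0^{1/2}$, we may assume
$A_0=I$. Maximality gives $\tr(A(x)-I)\le0$. Since $I\in\conv\{A(x)\}$, we also have
$\tr Q(y)\le\max_x\tr A(x)Q(y)\le2$.
\qed

\medskip

Let $(\phi_j)_{j\in J}$ be a finite family of non-zero vectors over a finite field. A set $S\subset J$ is called
independent if the vectors $(\phi_j)_{j\in S}$ are linearly independent, and $\rank S$ is the dimension
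of their span. The matroid polytope of the family and its symmetric version are
$$
  P=\conv\{{\bf 1}_S\mid S \mbox{ is independent}\},\qquad
  \widehat P=\{z\in\R^J\mid |z|\in P\}.
$$
If $0\le z'\le z$ and $z\in P$, then $z'\in P$. Hence $\widehat P$ is a symmetric convex body of the form
described in Theorem~\ref{mainth}. The product of $\widehat P$ and a cube has the same form. Clearly,
\begin{equation}\label{rk}
   \sum_{j\in S}z_j\le\rank S \qquad\mbox{for all } z\in P,\ S\subset J,
\end{equation}
and
\begin{equation}\label{cover}
   {\bf 1}_S/\kappa\in P \qquad\mbox{if $S$ can be partitioned into $\kappa$ independent sets.}
\end{equation}
All our oracles come from the following theorem of Cunningham \cite{Cu}.

\begin{fact}\label{oracle}
Given the vectors $\phi_j$ and a rational $z\in\R^J$, one can decide in deterministic polynomial time
whether $z\in P$.
\end{fact}

We now describe our vectors. Call a triple of positive integers $(q,m,k)$ {\em admissible} if $k\le m\le kq$
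and there is a smooth, projective, geometrically irreducible curve over $\F_q$ of genus $g\le k$ with more than $m$
rational points. We need two examples.
\begin{itemize}
\item[(i)] The triple $(q,q,k)$, with $q$ prime and $1\le k\le q$. The curve is the projective line.
\item[(ii)] The triple $(\ell^2,(\ell-1)\ell^j,\ell^j)$, with $\ell$ prime and $j\ge1$. The $j$-th curve in the tower of
Garcia and Stichtenoth \cite{GS} over $\F_{\ell^2}$ has genus at most $\ell^j$ and more than $(\ell-1)\ell^j$ rational points.
\end{itemize}

\begin{fact}\label{codes}
If $(q,m,k)$ is admissible, then there are linear spaces $L_1\subset L_2\subset\cdots$ of functions $[m]\to\F_q$
such that for all $i,j\ge1$

{\rm (a)} $fh\in L_{i+j}$ whenever $f\in L_i$ and $h\in L_j$;

{\rm (b)} $\dim L_j\le5kj$;

{\rm (c)} the restriction map $L_j\to\F_q^S$ is onto whenever $S\subset[m]$, $|S|\le2kj$.
\end{fact}

\pr
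Fix distinct rational points $p_0,\ldots,p_m$. Let $L_j$ consist of the evaluations at $p_1,\ldots,p_m$ of the
functions which are regular away from $p_0$ and have a pole of order at most $4kj$ there.
Then (a) is clear, and $\dim L_j\le4kj+1$. For $|S|\le2kj$ the divisor $4kj\,p_0-\sum_{i\in S}p_i$ has degree at least $2g$.
By the Riemann--Roch theorem, vanishing on $S$ imposes exactly $|S|$ independent conditions, which is (c).
\qed

\medskip

In example (i), $L_j$ is just the space of polynomial functions on $\F_q$ of degree at most $4kj$.

Fix an admissible triple and an integer $s\ge1$, and set
$$
   \Sigma=\F_q^s,\qquad t=\big\lceil (m/k)^{1/(s+1)}\big\rceil .
$$
Choose a basis of $L_t$, and let $v_i$ be the vector of values of the basis functions at $i\in[m]$.
By (c), any $2kt$ or fewer of the $v_i$ are linearly independent. For $a\in\Sigma$ let
$\mu(a)\in\F_q^{t^s}$ be the vector of all monomials $a_1^{\nu_1}\cdots a_s^{\nu_s}$ with $0\le\nu_1,\ldots,\nu_s<t$.
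One of its coordinates equals 1. Our family of vectors is
\begin{equation}\label{phi}
   \phi(i,a)=v_i\otimes\mu(a),\qquad (i,a)\in J=[m]\times\Sigma .
\end{equation}
The graph of a word $y\in\Sigma^m$ is the set $\Gamma(y)=\{(i,y_i)\mid i\in[m]\}\subset J$.

A set $\CC\subset\Sigma^m$ is called {\em $2k$-uniform} if any $2k$ or fewer coordinates of a uniformly chosen element of $\CC$ are
independent and uniformly distributed in $\Sigma$. By (c), the code $L_1^s\subset\Sigma^m$, which consists of
the words whose $s$ components all lie in $L_1$, is $2k$-uniform. Throughout, $Y$ is a uniformly distributed element of $\Sigma^m$.

The next theorem, proved in Section~\ref{last}, is our only tool for estimating $d_N$ from below.

\begin{theorem}\label{mt}
Let $\Sigma$ be any finite set with $|\Sigma|\ge2$, let $1\le k\le m$, and let $\CC\subset\Sigma^m$ be $2k$-uniform.
Let $u:\Sigma\to\R^d$ satisfy $\la u(a),u(a)\ra=\omega>0$ for all $a$, and put
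$\psi(y)=(u(y_1),\ldots,u(y_m))\in\R^{md}$. For a symmetric convex body $B\subset\R^{md}$ set
$$
  \alpha=\max_{x\in\CC}\|\psi(x)\|_{B^\circ},\qquad \beta=\big(\E\|\psi(Y)\|_B^3\big)^{1/3}.
$$
Then for every $N\le e^k$
$$
   d_N(B)\ge\frac{c\,m\,\omega}{\alpha\,\beta\,\ln(|\Sigma|m/k)}.
$$
\end{theorem}

\section{Proofs of the main results}
\label{main}

The first two lemmas show that the family (\ref{phi}) distinguishes codewords from random words.

\begin{lemma}\label{codeword}
For every $x\in L_1^s$ one has $\rank\Gamma(x)\le10kst$.
\end{lemma}

\pr
Consider the matrix with columns $\phi(i,x_i)$, $i\in[m]$. Each of its rows, as a function of $i$, is the product of an
element of $L_t$ and at most $s(t-1)$ elements of $L_1$. By Fact~\ref{codes}, all rows lie in $L_{2st}$,
and this space has dimension at most $10kst$.
\qed

\begin{lemma}\label{random}
Let $\kappa(y)$ be the least number of independent sets into which $\Gamma(y)$ can be partitioned. Then
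$(\E\,\kappa(Y)^3)^{1/3}\le5s$.
\end{lemma}

\pr
Let $W_0=\{0\}$ and let $W_i$ be the span of $\phi(1,Y_1),\ldots,\phi(i,Y_i)$. Call $i$ {\em saturated} if
$v_i\otimes\F_q^{t^s}\subset W_{i-1}$. Call $i$ {\em accidental} if it is not saturated, but $\phi(i,Y_i)\in W_{i-1}$.
The vectors $\phi(i,Y_i)$ with $i$ of neither kind are linearly independent.

There are fewer than $2kt$ saturated indices. Otherwise, since any $2kt$ of the $v_i$ are linearly independent,
we would have $m\ge\dim W_m\ge2kt\cdot t^s\ge2m$.

Condition on $Y_1,\ldots,Y_{i-1}$ and suppose that $i$ is not saturated. Some linear functional vanishes on $W_{i-1}$ but not on
$v_i\otimes\F_q^{t^s}$. Its value at $\phi(i,a)$ is a polynomial in $a\in\F_q^s$ of degree at most $st$ with a non-zero
coefficient. By the Schwartz--Zippel lemma, $i$ is accidental with conditional probability at most $st/q$.
Since $m\le kq$, the number $Z$ of accidental indices satisfies
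$$
   \E e^Z\le(1+2st/q)^m\le e^{2kst}.
$$
The inequality $\tau_+^3\le6e^\tau$ with $\tau=Z-2kst$ gives $(\E Z^3)^{1/3}\le2kst+2$.

Finally, every subset of $\Gamma(Y)$ with at most $2kt$ elements is independent, because the corresponding $v_i$ are.
So we may use one set for the saturated indices, $\lceil Z/(2kt)\rceil$ sets for the accidental ones, and one set for the rest.
Thus $\kappa(Y)\le3+Z/(2kt)$ and $(\E\,\kappa(Y)^3)^{1/3}\le s+4\le5s$.
\qed

\medskip

The third lemma is needed only for non-symmetric bodies. It uses the fact that a point of the convex hull of
many cones with a common apex, lying in complementary subspaces, projects close to the apex of one of them.

\begin{lemma}\label{cones}
Let $B_0\subset\R^d$ be a symmetric convex body with $d_{2N}(B_0)>2$, and let
$$
  B=\Big\{(h_j,z_j)_{j=1}^M\in(\R\times\R^d)^M \ \Big|\ \|z_j\|_{B_0}\le h_j \mbox{ for all } j,\ \ \sum_{j=1}^M h_j\le1\Big\}.
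$$
Then $d_N(B)\ge M$.
\end{lemma}

\pr
Suppose that (\ref{bm}) holds with $K'\in\SN_N$ and $\lam\le M$. Some block $(\eta,\zeta)$ of $b$ has $\eta\le1/M$.
The projection of $K'$ onto this block lies in $\{(h,z)\mid\|z\|_{B_0}\le h\}$ and contains
$$
   (1-\lam^{-1})(\eta,\zeta)+\lam^{-1}(\{1\}\times B_0).
$$
Let $K_0\subset\R^d$ be its section at the height $h_0=(1-\lam^{-1})\eta+\lam^{-1}$. Then $K_0\in\SN_N$ contains a
translate of $\lam^{-1}B_0$ and lies in $h_0B_0$. Therefore
$$
   2\lam^{-1}B_0\subset K_0-K_0\subset2h_0B_0 .
$$
This gives $d_{2N}(B_0)\le\lam h_0\le1+\lam/M\le2$, a contradiction.
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{mainth}: \ }
Put $\theta=n/\ln N$. If $\theta<16$, the cube will do. Otherwise choose a prime $\ell$ with
$\theta^{1/4}/2\le\ell\le\theta^{1/4}$, and let $k=\ell^j$ be the least power of $\ell$ with $k\ge\ln N$.
Then $j\ge1$ and $k\le\ell\ln N$. Take the admissible triple $(q,m,k)=(\ell^2,(\ell-1)k,k)$ and $s=1$, so that
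$t\le2\sqrt{\ell-1}$. Let $\widehat P$ be the body of the family (\ref{phi}). Its dimension is
$$
   mq\le\ell^4\ln N\le n .
$$

We apply Theorem~\ref{mt} to $\widehat P$ with $\CC=L_1$ and $u(a)=e_a\in\R^\Sigma$. Then $\omega=1$ and
$\psi(y)={\bf 1}_{\Gamma(y)}$. By (\ref{rk}) and Lemma~\ref{codeword}, $\alpha\le10kt$. By (\ref{cover}) and
Lemma~\ref{random}, $\beta\le5$. Since $|\Sigma|m/k\le\ell^3$,
$$
   d_N(\widehat P)\ge\frac{c\,(\ell-1)}{150\,t\ln\ell}\ge\frac{c'\sqrt\ell}{\ln\ell}\ge c''\theta^{1/9}.
$$
By (\ref{prod}) the same holds for $B=\widehat P\times[-1,1]^{n-mq}$. After row reduction, this body is specified by a matrix of size
at most $n\times n$ over a field with at most $n$ elements. Fact~\ref{oracle} provides the oracle.
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{third}: \ }
Taking $s$ large makes $t$ small, but raises the dimension of $\widehat P$ to $mq^s$. To avoid this cost we replace the
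orthogonal vectors $e_a$ by almost orthogonal ones.

Let $s=\lceil1/\eps\rceil$ and take the admissible triple $(q,q,k)$ with $q$ prime and $k\le q$. Let $P$ be the matroid polytope
of the family (\ref{phi}). Regard $a\in\Sigma=\F_q^s$ as a polynomial of degree less than $s$ in one variable, and let
$u(a)\in\R^{q^2}$ be the indicator of its graph in $\F_q\times\F_q$. Then
\begin{equation}\label{almost}
   \la u(a),u(a)\ra=q,\qquad 0\le\la u(a),u(a')\ra\le s\quad\mbox{for } a\ne a'.
\end{equation}
For $z=(z_1,\ldots,z_q)\in(\R^{q^2})^q$ define $Uz\in\R^J$ by $(Uz)(i,a)=\la z_i,u(a)\ra/q$, and set
$$
   B_k=\Big\{z\in[-1,1]^{q^3}\ \Big|\ \Big(|Uz|-\frac sq\,{\bf 1}_J\Big)_+\in P\Big\}.
$$
This set is compact, symmetric, and contains a neighborhood of the origin. It is convex, since $P$ is convex and is closed under
decreasing coordinates within the positive orthant. As $|J|=q^{s+1}$, the vectors (\ref{phi}) can be written down and membership in
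$B_k$ can be tested in polynomial time for fixed $s$.

We apply Theorem~\ref{mt} to $B_k$ with $\CC=L_1^s$ and $\omega=m=q$. If $x\in\CC$ and $z\in B_k$, then
(\ref{rk}) and Lemma~\ref{codeword} give
$$
   \la z,\psi(x)\ra=q\sum_{i=1}^q(Uz)(i,x_i)\le q\,(s+\rank\Gamma(x))\le11qkst .
$$
So $\alpha\le11qkst$. For any word $y$, (\ref{almost}) gives $0\le U\psi(y)\le{\bf 1}_{\Gamma(y)}+(s/q){\bf 1}_J$.
By (\ref{cover}), $\psi(y)/\kappa(y)\in B_k$, and hence $\beta\le5s$ by Lemma~\ref{random}. Since $t\le2q^{1/(s+1)}$, we obtain
\begin{equation}\label{bk}
   d_N(B_k)\ge\frac{c\,q^{1-1/(s+1)}}{s^3\,k\ln q}\qquad\mbox{for } N\le e^k .
\end{equation}

We may assume that $n$ is large. Let $q$ be the largest prime with $q^3\log_2(2q)\le n$; then
$q\ge c(n/\ln n)^{1/3}$. Let $B\subset\R^n$ be the product of the bodies $B_k$ over all powers of two $k\le q$ and of a cube.
If $\ln N\le q/2$, one of these $k$ lies in $[\ln N,2\ln N]$. Since $q^{1/(s+1)}\le n^{\eps/3}$, the theorem then follows from
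(\ref{prod}) and (\ref{bk}). If $\ln N>q/2$, it follows from $d_N(B)\ge1$, provided $c(\eps)$ is small enough.
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{nonsym}: \ }
Let $d=\lceil C\ln N\rceil$ with $C$ large. If $n\le d$, the cube will do. Otherwise Theorem~\ref{mainth} gives a
symmetric body $B_0\subset\R^d$ with a polynomial oracle and $d_{2N}(B_0)>2$. Apply Lemma~\ref{cones} with
$M=\lfloor n/(d+1)\rfloor\ge cn/\ln N$, and multiply the resulting body by a cube to reach dimension $n$.
A membership query reduces to at most $M$ queries to $B_0$ and to checking linear inequalities.
\qed

\medskip

\noindent
{\bf Remarks. 1.} The bound of Theorem~\ref{mainth} also applies to relaxations of the matroid polytope $P$ itself, in the usual sense of
combinatorial optimization. Indeed, if $K\in\SN_N$ and $P\subset K\subset\lam P$, then
$\widehat P\subset K-K\subset2\lam\widehat P$, so $2\lam\ge d_{2N}(\widehat P)$.

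\noindent
{\bf 2.} The proof of Theorem~\ref{mainth}, run with the triple $(q,q,k)$ and $s=1$, gives a matroid on the $n=q^2$ points of the
plane $\F_q^2$ with
$$
   d_N(\widehat P)\ge\frac{c\,n^{1/4}}{\sqrt k\,\ln n}\qquad\mbox{for } N\le e^k .
$$
A set of points is independent in this matroid if arbitrary values on it can be interpolated by a polynomial of degree at most $4kt$ in the
first variable and less than $t$ in the second.

\noindent
{\bf 3.} If no fast oracle is required, Theorem~\ref{mt} gives explicit bodies with the exponent $1/2$, which was obtained in \cite{LRT} for
random polytopes and linear lifts. Let $n\ge2$, $k=\lceil\ln N\rceil\le n$, and let $\CC\subset\{-1,1\}^n$ be an explicit $2k$-uniform set
with $|\CC|\le2(2n)^k$ (see \cite{ABI}). Take $u(a)=a$ and $B=(\CC\cup-\CC)^\circ$. Then $\alpha\le1$, and
$\beta\le C\sqrt{nk\ln n}$ by Hoeffding's inequality. Hence $d_N(B)\ge c\sqrt{n/\ln N}\,(\ln n)^{-3/2}$.

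\section{Proof of Theorem~\ref{mt}}
\label{last}

The general plan is that of \cite{LRS}: one factor of a positive semidefinite factorization is replaced by a square of low degree.
Testing a factorization against a planted distribution is the method of pseudo-calibration \cite{BHK}, applied to linear lifts in \cite{BCR}.
Kothari and Lin \cite{KL} factorize a matrix function on the Boolean cube after applying a noise operator to it, with a logarithmic loss in the degree.
The scheme of treating one coordinate at a time while controlling a weighted Gram matrix is used in \cite{OAI}, with the
Hilbert--Schmidt norm.

For our examples we need a version with no loss in the degree and with a noise parameter of the order $1/\ln(|\Sigma|m/k)$,
since Lemma~\ref{codeword} gains only a power of $m/k$. We get it by measuring the Gram matrix in the Schatten $p$-norm with $p$ close to 1.

Fix an orthonormal basis $\chi_0=1,\chi_1,\ldots,\chi_{|\Sigma|-1}$ of real functions on $\Sigma$ with the uniform measure. The products
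$\chi_\gamma(y)=\prod_i\chi_{\gamma_i}(y_i)$ form an orthonormal basis on $\Sigma^m$. Let $|\gamma|$ be the number of non-zero entries of $\gamma$.
For a scalar, vector or matrix function $f=\sum_\gamma f_\gamma\chi_\gamma$ and $0\le\rho\le1$ put
$$
   f^{\le j}=\sum_{|\gamma|\le j}f_\gamma\chi_\gamma,\qquad T_\rho f=\sum_\gamma\rho^{|\gamma|}f_\gamma\chi_\gamma .
$$
The operator $T_\rho$ is the product over $i$ of the operators $\rho\,\mathrm{Id}+(1-\rho)\E_i$, where $\E_i$ averages over the $i$-th coordinate.
So it preserves positive semidefiniteness and is a contraction in every $L_p$. We say that $f$ has degree at most $j$ if $f=f^{\le j}$, that is,
if $f$ is a sum of functions of at most $j$ coordinates each. For matrix functions, $\|f\|_p=(\E\|f(Y)\|_{HS}^p)^{1/p}$.

We need the following theorem of Bourgain \cite{Bo} (see also \cite[Section 10.4]{OD}).

\begin{fact}\label{proj}
There is an absolute constant $C_0\ge1$, independent of $\Sigma$ and $m$, such that $\|f^{\le j}\|_6\le C_0^j\|f\|_6$ for all $f$ and $j\ge0$.
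\end{fact}

It is usually stated for scalar functions. The matrix case follows by applying it to $\la f,g\ra$, where $g$ is a standard Gaussian matrix, and
averaging the sixth powers over $g$.

We begin with a trace inequality.

\begin{lemma}\label{trace}
Let $1<p\le2$ and $w>1$. Let $G$ be a random positive semidefinite matrix taking finitely many values, and put
$M=\E G$, $V=M-(\E G^{1/2})^2$. Then
$$
   \tr(M+(w-1)V)^p-\tr M^p\le\frac{w^p-1}{p-1}\,\big(\E\tr G^p-\tr M^p\big).
$$
\end{lemma}

\pr
Since $V=\E(G^{1/2}-\E G^{1/2})^2$, we have $0\preceq V\preceq M$. The function $\tau\mapsto\tau^{p-1}$ is operator monotone, so
$(M+\tau V)^{p-1}\preceq(1+\tau)^{p-1}M^{p-1}$ for $\tau\ge0$. Hence the left hand side equals
\begin{equation}\label{first}
   p\int_0^{w-1}\tr\big((M+\tau V)^{p-1}V\big)\,d\tau\le(w^p-1)\tr(M^{p-1}V).
\end{equation}

For real $\xi,\eta\ge0$ one has
\begin{equation}\label{scalar}
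   (p-1)\,\eta^{p-1}(\sqrt\xi-\sqrt\eta\,)^2\le\xi^p-\eta^p-p\,\eta^{p-1}(\xi-\eta).
\end{equation}
Indeed, this is equivalent to $(2p-1)\xi\eta^{p-1}\le\xi^p+(2p-2)\xi^{1/2}\eta^{p-1/2}$, a weighted arithmetic-geometric mean inequality.
Let $(\xi_i,a_i)$ and $(\eta_j,b_j)$ be the eigenvalues and orthonormal eigenvectors of $G$ and $M$. For any functions $f,h$ we have
$\tr f(G)h(M)=\sum_{i,j}f(\xi_i)h(\eta_j)\la a_i,b_j\ra^2$. Summing (\ref{scalar}) with the weights $\la a_i,b_j\ra^2$, we get
$$
  (p-1)\tr\big(M^{p-1}(G^{1/2}-M^{1/2})^2\big)\le\tr G^p-\tr M^p-p\tr\big(M^{p-1}(G-M)\big).
$$
The last term has mean zero, and
$$
   \E(G^{1/2}-M^{1/2})^2=V+(\E G^{1/2}-M^{1/2})^2\succeq V.
$$
Thus $(p-1)\tr(M^{p-1}V)\le\E\tr G^p-\tr M^p$. Together with (\ref{first}) this proves the lemma.
\qed

\medskip

For $w>1$ and $y\in\Sigma^m$, let $\Phi(y)$ be the column vector $(w^{-|\gamma|/2}\chi_\gamma(y))_\gamma$.
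It is the tensor product of the corresponding vectors $\Phi(y_1),\ldots,\Phi(y_m)$ for single coordinates.

\begin{lemma}\label{gram}
Let $1<p\le2$, $w\ge2$ and $\rho=(p-1)/(w^p-1)$. For every $Q:\Sigma^m\to\PSD^r$ there is a positive semidefinite matrix $\sigma$ of order
$|\Sigma|^mr$ such that
$$
   (\Phi(y)\otimes I)^T\sigma\,(\Phi(y)\otimes I)=T_\rho Q(y)\quad\mbox{for all } y,\qquad\mbox{and}\qquad \tr\sigma^p\le\E\tr Q(Y)^p .
$$
\end{lemma}

\pr
First let $m=1$. Put $M=\E Q$ and $G=T_\rho Q=\rho Q+(1-\rho)M$, so that $\E G=M$. Expand $G^{1/2}=\sum_jF_j\chi_j$, and form the block row
$$
   Z=(F_0,\sqrt w\,F_1,\ldots,\sqrt w\,F_{|\Sigma|-1}).
$$
Then $Z(\Phi(y)\otimes I)=G(y)^{1/2}$, so $\sigma=Z^TZ$ satisfies the required identity. The $F_j$ are symmetric and $\sum_jF_j^2=M$.
Hence $ZZ^T=M+(w-1)V$, where $V=M-F_0^2$. The matrices $Z^TZ$ and $ZZ^T$ have the same non-zero eigenvalues.
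By Lemma~\ref{trace} and the convexity of $A\mapsto\tr A^p$,
$$
   \tr\sigma^p-\tr M^p\le\rho^{-1}\big(\E\tr G^p-\tr M^p\big)\le\E\tr Q^p-\tr M^p .
$$

For $m>1$ we use induction on $m$, for all $r$ simultaneously. For each $y'\in\Sigma^{m-1}$, apply the case of one coordinate to $Q(y',\cdot)$.
This gives a function $Q':\Sigma^{m-1}\to\PSD^{|\Sigma|r}$ such that $\E\tr(Q')^p\le\E\tr Q^p$ and
\begin{equation}\label{step}
   (\Phi(y_m)\otimes I)^TQ'(y')(\Phi(y_m)\otimes I)=\big(\rho\,Q+(1-\rho)\E_mQ\big)(y',y_m).
\end{equation}
The induction hypothesis gives $\sigma\succeq0$ with $\tr\sigma^p\le\E\tr(Q')^p$ and
$(\Phi(y')\otimes I)^T\sigma(\Phi(y')\otimes I)=T_\rho Q'(y')$. Applying $T_\rho$ in the variables $y'$ to both sides of (\ref{step}) and substituting
this expression for $T_\rho Q'$, we obtain the required identity.
\qed

\medskip

We can now approximate $T_\rho Q$ by a function of low degree without losing positivity.

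\begin{lemma}\label{approx}
Let $1\le k\le m$. There is $\rho\in(0,1)$ with $\rho\ge c/\ln(|\Sigma|m/k)$ such that for every $r$ and every $Q:\Sigma^m\to\PSD^r$ one can find
$R:\Sigma^m\to\PSD^r$ of degree at most $k$ with
$$
   \|T_\rho Q-R\|_2\le r\,200^{-k}\,\|\tr Q\|_3 .
$$
\end{lemma}

\pr
Put $p'=2+\ln(|\Sigma|m/k)$ and $p=p'/(p'-1)\in(1,2)$. Let $w\ge e$ be a large absolute constant, and let
$\rho=(p-1)/(w^p-1)$. Then $\rho\ge1/(w^2p')$, which is of the required order.

We may assume $\|\tr Q\|_3=1$. The matrix $\sigma$ of Lemma~\ref{gram} then satisfies $\tr\sigma^p\le\E(\tr Q)^p\le1$.
Set $F(y)=\sigma^{1/2}(\Phi(y)\otimes I)$, so that $F^TF=T_\rho Q$ and
$$
   \|F\|_6^2=\|T_\rho\tr Q\|_3\le1 .
$$
The coefficients of $F$ satisfy $\|F_\gamma\|_{HS}^2=w^{-|\gamma|}\tr\sigma_{\gamma\gamma}$, where $\sigma_{\gamma\gamma}$ are the diagonal
$r\times r$ blocks of $\sigma$. Let $\Delta$ be the diagonal matrix with the blocks $e^{-|\gamma|}I$. By the choice of $p'$,
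$$
   \tr\Delta^{p'}=r\big(1+(|\Sigma|-1)e^{-p'}\big)^m\le re^k .
$$
H\"older's inequality for Schatten norms yields
$$
   \sum_\gamma(w/e)^{|\gamma|}\|F_\gamma\|_{HS}^2=\tr\sigma\Delta\le(re^k)^{1/p'}\le re^k .
$$
Write $F=F'+F''$, where $F'=F^{\le k/2}$. Then $\|F''\|_2^2\le re^k(e/w)^{k/2}$. By Fact~\ref{proj}, $\|F'\|_6\le C_0^k$ and $\|F''\|_6\le2C_0^k$. Hence
$$
   \|F''\|_4\le\|F''\|_2^{1/4}\|F''\|_6^{3/4}\le2C_0^k\big(re^k(e/w)^{k/2}\big)^{1/8}.
$$
The function $R=(F')^TF'$ is positive semidefinite and has degree at most $k$. Since $T_\rho Q-R=F^TF''+(F'')^TF'$,
$$
  \|T_\rho Q-R\|_2\le(\|F\|_4+\|F'\|_4)\,\|F''\|_4\le r\big(4C_0^2\,e^{1/8}(e/w)^{1/16}\big)^k .
$$
It remains to choose $w$ so that the last bracket is at most $1/200$.
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{mt}: \ }
Suppose that (\ref{bm}) holds with $K'\in\SN_N$. Then the symmetric body $K=(K'-K')/2\in\SN_{2N}$ satisfies $K\subset B\subset\lam K$.
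Put $h(y)=\|\psi(y)\|_B>0$. For $x\in\CC$ and $y\in\Sigma^m$ we have $\psi(x)/\alpha\in K^\circ$ and $\psi(y)/(\lam h(y))\in K$.
Apply Fact~\ref{factor} to these points and multiply $Q(y)$ by $\lam\alpha h(y)$. We get $r\le2N+1\le3e^k$ and matrices $A(x),Q(y)\in\PSD^r$ such that
\begin{equation}\label{slack}
   \tr A(x)Q(y)=\lam\alpha\,h(y)-\la\psi(x),\psi(y)\ra,
\end{equation}
$$
   \|A(x)\|_{HS}\le\tr A(x)\le r,\qquad \|\tr Q\|_3\le2\lam\alpha\beta .
$$
Let $\rho$ and $R$ be given by Lemma~\ref{approx}, and let $X$ be uniformly distributed in $\CC$. Since $\CC$ is $2k$-uniform,
\begin{equation}\label{design}
   \E f(X)=\E f(Y)\qquad\mbox{for every $f$ of degree at most } 2k .
\end{equation}

For fixed $x$, apply the operator $f\mapsto(T_\rho f)^{\le k}$ to both sides of (\ref{slack}) as functions of $y$.
Then substitute $x=y=X$ and take the expectation. By (\ref{design}), $\E(T_\rho h)^{\le k}(X)=\E h(Y)\le\beta$.
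The function $\psi$ has degree at most one, and with $\bar u=\E u(Y_1)$ we have
$$
   \E\la\psi(X),T_\rho\psi(X)\ra=m\big(\rho\,\omega+(1-\rho)\la\bar u,\bar u\ra\big)\ge\rho\,m\omega .
$$
Therefore
\begin{equation}\label{upper}
   \E\tr\big(A(X)\,(T_\rho Q)^{\le k}(X)\big)\le\lam\alpha\beta-\rho\,m\omega .
\end{equation}

To bound the left hand side from below, write $(T_\rho Q)^{\le k}=R+D$, where $D=(T_\rho Q-R)^{\le k}$.
The function $\|D(\cdot)\|_{HS}^2$ has degree at most $2k$, so by (\ref{design})
$$
   \big(\E\|D(X)\|_{HS}^2\big)^{1/2}=\|D\|_2\le\|T_\rho Q-R\|_2\le2r\,200^{-k}\lam\alpha\beta .
$$
Since $A(X)$ and $R(X)$ are positive semidefinite, $\tr A(X)R(X)\ge0$. So the left hand side of (\ref{upper}) is at least
$$
   -2r^2\,200^{-k}\lam\alpha\beta\ge-18\,(e^2/200)^k\lam\alpha\beta\ge-\lam\alpha\beta .
$$
We conclude that $2\lam\alpha\beta\ge\rho\,m\omega$. Since $\rho\ge c/\ln(|\Sigma|m/k)$, the theorem follows.
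\qed

\end{document}
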